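\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Bit}{\{0,1\}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Expect}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Cert}{\mathsf{Cert}}
\newcommand{\Prove}{\mathsf{Prove}}
\newcommand{\Verify}{\mathsf{Verify}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\spn}{\mathrm{span}}

\title{Recognition is not Compression:\\ Separating Incompressibility from Pseudoentropy}
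\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
There are two classical measures of how random a distribution is to an efficient observer: the \emph{incompressibility} of Yao (FOCS'82) and the \emph{pseudoentropy} of H{\aa}stad, Impagliazzo, Levin and Luby (SICOMP'99). Pseudoentropy implies incompressibility, and the converse is a long-standing open problem. The known counterexamples need an oracle (Wee, CCC'04) or a shared random string (Hsiao, Lu and Reyzin, Eurocrypt'07).

We show that the converse fails in the plain model, under standard assumptions. Suppose that the decisional linear assumption holds in bilinear groups and that the polynomial hierarchy does not collapse. Then, for every $\epsilon>0$, there are sets $S\subseteq\Bit^N$ of size at most $2^{N^\epsilon}$ that polynomial-size circuits can recognize and sample uniformly but, for infinitely many $N$, cannot compress below $N^{1-\epsilon}$ bits. With fully homomorphic encryption, we obtain a source of pseudoentropy $N^\epsilon$ that cannot be compressed below $N-N^\epsilon$ bits. Under further complexity assumptions, the sampler and the membership test are uniform algorithms.

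The lower bounds also hold for the training loss of every efficient autoregressive or variational model. Being able to generate and to recognize data perfectly therefore does not imply being able to compress it.
\end{abstract}

\section{Introduction}

What does it mean for an efficient observer to have found the structure in a source of data? One answer, in the spirit of Turing's imitation game \cite{turing}, is that the observer can tell real samples from imitations. Another, in the spirit of Shannon, is that the observer can describe real samples briefly.

Each answer has given cryptography a notion of computational entropy. A distribution has \emph{pseudoentropy} $k$ \cite{hill} if some distribution of entropy $k$ imitates it well enough to fool every efficient test. It is \emph{$k$-incompressible} \cite{yao} if no efficient encoder and decoder can represent its samples with fewer than $k$ bits. Language models are scored by a third quantity, their next-token prediction loss. Mazor, Morgan and Pass \cite{mmp} recently showed that this quantity, whose cryptographic counterpart is \emph{next-bit pseudoentropy}, is the best length achievable by \emph{monotone} compression. Up to small additive terms, the three notions are ordered as follows \cite{bsw,hms}:
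\[
\text{pseudoentropy}\;\le\;\text{incompressibility}\;\le\;\text{next-bit pseudoentropy}.
\]
The second inequality can be far from tight if one-way functions exist \cite{hms,mmp}.

The first inequality is much older and has been harder to understand. If it were tight, every regularity that an efficient test can detect could also be exploited by an efficient compressor. Compression would then be a complete measure of the structure visible to an efficient observer. This leads to the following question:

\begin{center}
\emph{Can every samplable distribution of low pseudoentropy be compressed efficiently?}
\end{center}

The question was posed by Impagliazzo (see \cite{wee}), and a version for sparse languages in $\mathsf P$ goes back to Goldberg and Sipser \cite{gs85}. There are positive answers in special cases. Barak, Shaltiel and Wigderson \cite{bsw} showed that the two notions essentially agree for circuits with access to the polynomial hierarchy. Trevisan, Vadhan and Zuckerman \cite{tvz} compressed the uniform distribution on an efficiently recognizable set when the set is very dense or self-reducible. On the negative side, Goldberg and Sipser \cite{gs85} and Wee \cite{wee} gave counterexamples relative to oracles. Hsiao, Lu and Reyzin \cite{hlr} separated the \emph{conditional} versions of the two notions, which amounts to a separation in the shared random string model. To our knowledge, no separation of the original notions from standard assumptions was known.

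In this work we give such a separation, and the gap is nearly as large as it can be.

\subsection{Our Results}

As in \cite{hms,mmp}, efficient algorithms are non-uniform unless we say otherwise.

\paragraph{Incompressibility does not imply pseudoentropy.}
Our main result uses the decisional linear assumption (DLIN) in bilinear groups \cite{bbs}.

\begin{theorem}[Theorem \ref{thm:main}, informal]\label{thm:informal}
Assume DLIN and $\coNP\not\subseteq\NP/\poly$. For every $\epsilon>0$ there is a family of sets $S\subseteq\Bit^N$ such that:
\begin{itemize}
\item Membership in $S$ is efficiently decidable, and the uniform distribution $D$ on $S$ is efficiently samplable.
\item The entropy and the pseudoentropy of $D$ both equal $\log|S|\le N^\epsilon$, up to a negligible term.
\item On an infinite set of lengths, every efficient compression scheme for $D$ has expected length at least $N^{1-\epsilon}$.
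\end{itemize}
If leveled fully homomorphic encryption also exists, there is a samplable distribution of pseudoentropy at most $N^\epsilon$ for which the lower bound is $N-N^\epsilon$.
\end{theorem}

The second assumption holds unless the polynomial hierarchy collapses \cite{yap}. If it holds at all large input lengths, then so does the lower bound. Some cryptographic assumption is unavoidable, since a samplable source that is incompressible well beyond its entropy yields one-way functions \cite{hms}. We do not know whether one-way functions can replace DLIN.

Both notions have several variants in the literature \cite{bsw,karanko}, and the separation is not sensitive to the choice. A single deterministic test witnesses the low pseudoentropy. The lower bound holds even against randomized compressors that succeed with only inverse-polynomial probability.

\paragraph{Generative models.}
We prove the lower bound for a class much larger than compression schemes. A \emph{variational model} generates its output with the help of latent variables and is scored by the negative evidence lower bound \cite{kw}. Autoregressive models are of this form, as are discrete variational autoencoders and discrete diffusion models.

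\begin{theorem}[Theorem \ref{thm:main} and Claim \ref{clm:consequences}, informal]
The lower bounds of Theorem \ref{thm:informal} hold for the loss of every efficient variational model. They also hold per sample when polynomially many independent samples are modeled or compressed jointly.
\end{theorem}

By contrast, the energy function that is $0$ on $S$ and infinite elsewhere is efficiently computable and describes $D$ exactly. Earlier work has established limitations of autoregressive and insertion-based generation \cite{lin,arnon,mmp}. For our source, changing the generation order or adding latent variables does not bring the variational loss anywhere near the entropy.

\paragraph{Uniform samplers.}
The only advice used by the sampler and the test in Theorem \ref{thm:informal} is one unsatisfiable formula per length. Stronger complexity assumptions remove it.

\begin{theorem}[Theorem \ref{thm:uniform}, informal]
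Assume DLIN, $\mathsf{prBPP}=\mathsf{prP}$ and $\mathsf{NE}\ne\mathsf{coNE}$. Then the gap between $N^\epsilon$ and $N^{1-\epsilon}$ is attained infinitely often by a uniform sampler with a uniform test. If DLIN is quasi-polynomially hard and there is no optimal propositional proof system, the sets form a language in $\mathsf P$ with at most $2^{N^\epsilon}$ strings of every length $N$.
\end{theorem}

The last statement gives a conditional negative answer, without an oracle, to the question of Goldberg and Sipser.

\subsection{Technical Overview}

The usual way to prove that a source is incompressible is to show that it looks like a source of high entropy. That is exactly the statement we need to be false. We will therefore apply this argument to a different source, which no short certificate can tell apart from ours.

\paragraph{Compressors as refutations.}
To each formula $\psi$ we attach an efficiently samplable source $D_\psi$ with two properties:
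\begin{itemize}
\item If $\psi$ is unsatisfiable, $D_\psi$ lives in a small set that is efficiently recognizable.
\item If $\psi$ is satisfiable, $D_\psi$ is indistinguishable from a source of high entropy.
\end{itemize}
One can check that a compressor works for $D_\psi$ by running it on samples. By the second property, a small working compressor is then a short proof that $\psi$ is unsatisfiable. Unless $\coNP\subseteq\NP/\poly$, some unsatisfiable formulas have no such proof. Their sources are incompressible, and by the first property they have low pseudoentropy. The argument treats the two notions differently because a compressor certifies its own quality, whereas a test does not certify that it accepts few strings.

\paragraph{Keeping the set small.}
A first attempt at $D_\psi$ is a pseudorandom string $v$ together with a non-interactive witness-indistinguishable proof $\pi$ of the statement ``$v$ is in the range of the generator, or $\psi$ is satisfiable.'' This has the second property. If $\psi$ is unsatisfiable, few strings $v$ have a proof. However, $\pi$ is longer than $v$ and far from unique, so the number of accepted \emph{pairs} $(v,\pi)$ is too large to give any gap.

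We need a statement about $v$ that is much shorter than $v$. We therefore construct \emph{certifiable generators}. Their output $v$ looks highly random, yet it can be publicly mapped to a tiny circuit $C_v$ that is satisfiable for honest $v$ and for few $v$ overall.

\paragraph{Certifiable generators from bilinear groups.}
The output consists of $d$ matrices $K_1,\dots,K_d$ of shape $(n-2)\times n$ and a tensor $T$ with $n^d$ entries, all given in the exponent. The tensor is a random element of $\ker K_1\otimes\dots\otimes\ker K_d$, and anyone can check this membership with the pairing. The circuit $C_v$ only checks that the matrices have full rank, so its size is linear in $d$. Full rank confines $T$ to a space of dimension $2^d$. Under DLIN, however, the output is indistinguishable from one in which the matrices have rank $2$ and $T$ is uniform in a space of dimension $(n-2)^d$. A large constant $d$ gives the gap.

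\paragraph{Comparison with \cite{hlr} and \cite{ilango}.}
Hsiao, Lu and Reyzin \cite{hlr} introduced the idea of attaching a proof to a pseudorandom string. They use zero-knowledge proofs that are unique given a shared random string, and they condition on that string. Their argument needs the conditioning. If the string is made part of the sample, simulation proves as much pseudoentropy as incompressibility. If it is fixed, a non-uniform compressor may depend on it.

Proving a disjunction with an auxiliary statement is due to Feige, Lapidot and Shamir \cite{fls}. The idea of taking that statement to be false but hard to refute comes from Kuykendall and Zhandry \cite{kz} and from Ilango \cite{ilango}, who showed that it preserves the falsifiable consequences of zero knowledge. Related arguments appear in \cite{ilw,gjk}. We use this idea to keep a falsifiable property, incompressibility, while destroying the property from which it is normally derived. This requires control over the number of accepted strings, which is what certifiable generators provide.

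Our tensor generator is related to the functions of Naor and Reingold \cite{nr} and Lysyanskaya \cite{lys}. Our second generator adapts the short proofs of Gentry et al.\ \cite{ggipss}. The proof system is a variant of that of Groth, Ostrovsky and Sahai \cite{gos}, to which we add an exact count of the accepted proofs.

\section{Definitions}\label{sec:definitions}

Logarithms are base $2$, and $H$ denotes Shannon entropy. A distribution has \emph{min-entropy} at least $k$ if every outcome has probability at most $2^{-k}$. We write $D^t$ for $t$ independent samples from $D$. All families are indexed by a security parameter $n$ and need only be defined for sufficiently large $n$.

Two families are \emph{indistinguishable} if every polynomial-size circuit family has negligible advantage in telling them apart. We allow samplers to use rejection sampling, for instance to draw a uniform element of $\Zp$. Such a sampler runs in expected polynomial time, and can be truncated to strict polynomial time with any desired statistical error $2^{-\poly(n)}$.

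\subsection{Pseudoentropy and Incompressibility}

Let $\D=\{D_n\}$ be a family of distributions with $D_n$ over $\Bit^{N(n)}$, where $N$ is a polynomial.

\begin{definition}[\cite{hill}]
$\D$ has \textbf{pseudoentropy} at least $k(\cdot)$ if it is indistinguishable from a family $\{Y_n\}$ with $H(Y_n)\ge k(n)$.
\end{definition}

\begin{fact}\label{fact:test}
Suppose that $D_n$ is supported in a set $S_n$ that is decidable by polynomial-size circuits. Then every family $\{Y_n\}$ indistinguishable from $\D$ satisfies $H(Y_n)\le\log|S_n|+\nu(n)$ for a negligible $\nu$.
\end{fact}
\begin{proof}
The membership test shows that $\gamma=\Pr[Y_n\notin S_n]$ is negligible. Conditioning on whether $Y_n\in S_n$ gives $H(Y_n)\le h(\gamma)+\log|S_n|+\gamma N$, where $h$ is the binary entropy function.
\end{proof}

The same proof applies when indistinguishability is required only on an infinite set of values of $n$, and gives the bound on that set.

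\begin{definition}[\cite{yao,bsw}]
Let $I\subseteq\Nat$ be infinite. $\D$ is \textbf{$k$-incompressible} on $I$ if, for all polynomial-size circuits $\Enc_n:\Bit^{N(n)}\to\Bit^{\ell(n)}$ and $\Dec_n$, there is a negligible $\nu$ such that for all $n\in I$:
\[
\Pr_{x\gets D_n}[\Dec_n(\Enc_n(x))=x]\le 2^{\ell(n)-k(n)}+\nu(n).
\]
\end{definition}

Allowing randomized circuits, even with shared coins, gives the same notion, since the best coins can be fixed.

\subsection{Variational Models}

A \emph{next-bit circuit} with $b$ output bits maps a prefix, and possibly some side information, to an integer $j$. The next bit is then $1$ with probability $\min(1,j/2^{b-1})$. Every such circuit defines a distribution on strings of a given length. This distribution can be sampled exactly, and its probabilities computed exactly, in polynomial time.

\begin{definition}
A \textbf{variational model} $\M$ for $\Bit^N$ consists of an integer $r\ge0$ and two next-bit circuits. The first defines a distribution $P(z,x)$ on $\Bit^r\times\Bit^N$. The second defines, for each $x$, a distribution $Q(z\mid x)$ on $\Bit^r$. The \textbf{loss} of $\M$ on $x$ is the random variable
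\[
L(\M,x)=\log\frac{Q(z\mid x)}{P(z,x)},\qquad z\gets Q(\cdot\mid x),
\]
which may be $+\infty$. The \textbf{size} of $\M$ is the length of its description, with $r$ written in unary.
\end{definition}

The expectation of $L(\M,x)$ is the negative evidence lower bound. For $r=0$ it is the negative log-likelihood of an autoregressive model. A model of size $s$ always has loss at least $-s^2$, because every nonzero value of $Q(z\mid x)$ is at least $2^{-s^2}$.

\begin{claim}\label{clm:counting}
If $Y$ has min-entropy at least $k$, then for every variational model $\M$ and every $\ell$:
\[
\Pr_{x\gets Y}[L(\M,x)\le\ell]\le2^{\ell-k}.
\]
\end{claim}
\begin{proof}
The probability is the sum of $Y(x)Q(z\mid x)$ over the pairs with $Q(z\mid x)\le2^\ell P(z,x)$. Each term is at most $2^{\ell-k}P(z,x)$, and $P$ sums to $1$.
\end{proof}

Our lower bounds say that no small model noticeably violates this inequality.

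\begin{definition}\label{def:unmodelable}
Let $D$ be a distribution over $\Bit^N$ and let $k\ge 0$ be an integer. An \textbf{$s$-attack} is a triple $(t,\M,\ell)$, where $1\le t\le s$, $\M$ is a variational model for $\Bit^{tN}$ of size at most $s$, and $\ell$ is an integer with $-s^2\le\ell\le tk$. Its \textbf{advantage} on $D$ is
\[
\Pr_{x\gets D^t}[L(\M,x)\le\ell]-2^{\ell-tk}.
\]
We call $D$ \textbf{$(k,s)$-unmodelable} if every $s$-attack has advantage less than $1/s$. A family $\D$ is \textbf{$k$-unmodelable} on $I$ if, for every constant $c$, $D_n$ is $(k(n),n^c)$-unmodelable for all sufficiently large $n\in I$.
\end{definition}

For $\ell$ outside the stated range the advantage is negative, so the restriction loses nothing. Note also that a $(k,s)$-unmodelable distribution is $(k,s')$-unmodelable for all $s'\le s$.

\begin{claim}\label{clm:consequences}
Let $\D$ be $k$-unmodelable on $I$, where $k\le N$. Then $\D$ is $k$-incompressible on $I$. Moreover, for every polynomial $t=t(n)$, each of the following is at least $tk-3$ for all sufficiently large $n\in I$:
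\begin{enumerate}
\item the expected loss on $D_n^t$ of any polynomial-size family of variational models;
\item the expected length on $D_n^t$ of any variable-length compression scheme with polynomial-size encoding and decoding that is correct on the support.
\end{enumerate}
\end{claim}
\begin{proof}
Given $(\Enc,\Dec)$ with $\ell$-bit codewords, let $Q(\cdot\mid x)$ be the point mass on $\Enc(x)$. Let $P$ choose $z\in\Bit^\ell$ uniformly and set $x=\Dec(z)$. This model has polynomial size. Its loss is $\ell$ if $\Dec(\Enc(x))=x$ and infinite otherwise. This proves incompressibility, and the same argument applies to $D_n^t$.

For (1), let the model have size $s$ and write $L$ for its loss. For every constant $c$ and all large $n\in I$,
\[
\Expect\big[\max(0,tk-\lceil L\rceil)\big]=\sum_{j\ge1}\Pr[L\le tk-j]\le\sum_{j=1}^{tk+s^2}\big(2^{-j}+n^{-c}\big).
\]
For $c$ large enough this is at most $2$, and $L\ge\lceil L\rceil-1$ gives the bound.

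For (2), codewords of length at most $\ell$ can be padded invertibly to exactly $\ell+1$ bits. Hence $\Pr[\len(\Enc(x))\le tk-j]\le2^{1-j}+n^{-c}$ for $1\le j\le tk$. For $c$ large enough, these probabilities sum to at most $3$.
\end{proof}

\subsection{Witness-Indistinguishable Proofs}

Statements are circuits of NAND gates with a designated output wire. The \emph{wires} of a circuit are its inputs and the outputs of its gates.

\begin{definition}
A \textbf{non-interactive witness-indistinguishable proof system} (NIWI) consists of uniform polynomial-time algorithms $\Prove$ and $\Verify$, the latter deterministic. The length of a proof is a fixed polynomial in $n$ and the numbers of inputs and gates of the statement. We require:
\begin{itemize}
\item (Completeness.) If $C(w)=1$, then $\Verify(1^n,C,\Prove(1^n,C,w))$ always accepts.
\item (Soundness.) If $C$ is unsatisfiable, then $\Verify(1^n,C,\pi)$ rejects every $\pi$.
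\item (Witness indistinguishability.) For all polynomial-size circuits $C_n$ with $C_n(w_n)=C_n(w'_n)=1$, the families $\{\Prove(1^n,C_n,w_n)\}$ and $\{\Prove(1^n,C_n,w'_n)\}$ are indistinguishable.
\end{itemize}
The system is \textbf{flat} if, whenever $C$ has exactly one satisfying assignment, the honest proof is uniform on the set of accepted proofs, and the size of this set depends only on $n$ and the numbers of inputs and gates of $C$.
\end{definition}

\section{Incompressibility Without Pseudoentropy}\label{sec:general}

In this section we derive the separation from a NIWI and the following primitive. Both are constructed in Section \ref{sec:instantiation}.

\begin{definition}\label{def:generator}
Let $m$ and $\sigma\ge n$ be polynomials, and let $k\le m$ be a polynomial-time computable integer function. A \textbf{certifiable generator} with length $m$, certificate size $\sigma$ and entropy $k$ is a pair of uniform polynomial-time algorithms. The randomized algorithm $\Gen(1^n)$ outputs $v\in\Bit^{m(n)}$ and a witness $w$. The deterministic algorithm $\Cert(1^n,v)$ maps every $v\in\Bit^{m(n)}$ to a circuit $C_v$ with at most $\sigma(n)$ wires, whose numbers of inputs and gates are fixed polynomials in $n$. We require:
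\begin{itemize}
\item (Completeness.) Every output $(v,w)$ of $\Gen(1^n)$ has $C_v(w)=1$.
\item (Sparsity.) $C_v$ is satisfiable for at most $2^{\sigma(n)}$ strings $v$.
\item (Pseudoentropy.) The output $v$ is indistinguishable from a family $\{V'_n\}$ of min-entropy at least $k(n)$.
\end{itemize}
The generator is \textbf{flat} if $v$ is uniform among the strings for which $C_v$ is satisfiable, and each such $C_v$ has exactly one satisfying assignment.
\end{definition}

Fix a NIWI and a certifiable generator. Let $\psi$ be a formula with a description of at most $n$ bits, viewed as a function of $a\in\Bit^n$. For $v\in\Bit^{m(n)}$, define
\[
C_{v,\psi}(w,a)=\big(C_v(w)\wedge(a=0^n)\big)\vee\psi(a).
\]
Pad this circuit with dummy gates so that its number of gates is a fixed polynomial in $\sigma(n)$. Proofs for it then have a common length $\mu(n)\le\sigma(n)^{c_0}$, where the constant $c_0$ depends only on the NIWI. Let $N=m+\mu$, which is a polynomial in $n$. Define a distribution and a set over $\Bit^{N(n)}$ by
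\begin{align*}
D_{n,\psi}&=\big\{(v,w)\gets\Gen(1^n),\ \pi\gets\Prove(1^n,C_{v,\psi},(w,0^n)):(v,\pi)\big\},\\
S_{n,\psi}&=\big\{(v,\pi):\Verify(1^n,C_{v,\psi},\pi)\text{ accepts}\big\}.
\end{align*}
Given $1^n$ and $\psi$, a uniform polynomial-time algorithm samples $D_{n,\psi}$, and another decides $S_{n,\psi}$. By completeness, $D_{n,\psi}$ is supported in $S_{n,\psi}$.

We say that unsatisfiability is \emph{almost-everywhere hard} if, for every polynomial $q$ and all large $n$, no nondeterministic circuit of size $q(n)$ accepts exactly the unsatisfiable formulas of length at most $n$.

\begin{theorem}\label{thm:general}
If $\coNP\not\subseteq\NP/\poly$, there are formulas $\psi_n$ and an infinite set $I$ such that $\{D_{n,\psi_n}\}$ is $k$-unmodelable on $I$ and $|S_{n,\psi_n}|\le2^{\sigma(n)+\mu(n)}$ for all large $n$. If the NIWI and the generator are flat, $D_{n,\psi_n}$ is uniform on $S_{n,\psi_n}$. If unsatisfiability is almost-everywhere hard, one can take $I=\Nat$.
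\end{theorem}

\subsection{Unsatisfiability Implies Low Pseudoentropy}

\begin{lemma}\label{lem:unsat}
If $\psi$ is unsatisfiable, then $|S_{n,\psi}|\le2^{\sigma(n)+\mu(n)}$. If in addition the NIWI and the generator are flat, then $D_{n,\psi}$ is uniform on $S_{n,\psi}$.
\end{lemma}
\begin{proof}
The satisfying assignments of $C_{v,\psi}$ are exactly the pairs $(w,0^n)$ with $C_v(w)=1$. By soundness and sparsity, at most $2^{\sigma}$ strings $v$ have an accepted proof, and each has at most $2^\mu$ of them.

In the flat case, $v$ is uniform among the strings that have an accepted proof. For each of these, $C_{v,\psi}$ has exactly one satisfying assignment. All of them therefore have the same number of accepted proofs, and $\pi$ is uniform among those proofs.
\end{proof}

\subsection{Compression Implies Unsatisfiability}

\begin{lemma}\label{lem:sat}
For every constant $c$, all sufficiently large $n$, and every satisfiable $\psi$ of length at most $n$, every $n^c$-attack has advantage at most $n^{-c}/3$ on $D_{n,\psi}$.
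\end{lemma}
\begin{proof}
Suppose that, for infinitely many $n$, a satisfiable formula $\psi$ and an attack $(t,\M,\ell)$ violate the bound. For each such $n$, fix these objects and an assignment $a$ with $\psi(a)=1$. The pair $(0,a)$ satisfies $C_{v,\psi}$ for \emph{every} $v$, so we can define
\begin{align*}
Y_1&=\big\{(v,w)\gets\Gen(1^n):(v,\Prove(1^n,C_{v,\psi},(0,a)))\big\},\\
Y_2&=\big\{v\gets V'_n:(v,\Prove(1^n,C_{v,\psi},(0,a)))\big\}.
\end{align*}
A distinguisher between $D_{n,\psi}$ and $Y_1$ keeps its advantage for some fixed $(v,w)$. It then distinguishes proofs of one statement made with two witnesses, so its advantage is negligible. Next, $Y_1$ and $Y_2$ result from applying the same polynomial-size randomized circuit to the generator's output and to $V'_n$, so they are indistinguishable as well. By a hybrid argument over the $t\le n^c$ samples, $D_{n,\psi}^t$ is indistinguishable from $Y_2^t$, which has min-entropy at least $tk$.

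Consider the test that, on input $x$, draws $z\gets Q(\cdot\mid x)$ and accepts if $Q(z\mid x)\le2^\ell P(z,x)$. It has polynomial size and accepts with probability $\Pr[L(\M,x)\le\ell]$. By Claim \ref{clm:counting}, it accepts $Y_2^t$ with probability at most $2^{\ell-tk}$. By assumption, it accepts $D_{n,\psi}^t$ with probability more than $2^{\ell-tk}+n^{-c}/3$. This is a contradiction.
\end{proof}

The next lemma turns successful attacks into nondeterministic refutations.

\begin{lemma}\label{lem:circuit}
For every constant $c\ge1$ there are polynomial-size nondeterministic circuits $R_n$ with the following behavior for all large $n$, on formulas $\psi$ of length at most $n$. If $\psi$ is satisfiable, $R_n$ rejects. If $D_{n,\psi}$ is not $(k(n),n^c)$-unmodelable, $R_n$ accepts.
\end{lemma}
\begin{proof}
There are $2^{O(n^c)}$ pairs consisting of a formula $\psi$ and an $n^c$-attack. Given such a pair, estimate the advantage by running the test from Lemma \ref{lem:sat} on independent samples from $D^t_{n,\psi}$. By Hoeffding's inequality and a union bound, polynomially many samples suffice for some single choice of coins to give error at most $n^{-c}/4$ on all pairs at once. Fix these coins.

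The circuit $R_n$ guesses an $n^c$-attack and accepts if the estimate is at least $\frac23n^{-c}$. If $\psi$ is satisfiable, Lemma \ref{lem:sat} shows that every estimate is at most $\frac7{12}n^{-c}$. If some attack has advantage at least $n^{-c}$, its estimate is at least $\frac34n^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Call $n$ \emph{$c$-good} if $D_{n,\psi}$ is $(k(n),n^c)$-unmodelable for some unsatisfiable $\psi$ of length at most $n$. If $n$ is large and not $c$-good, the circuit $R_n$ of Lemma \ref{lem:circuit} accepts exactly the unsatisfiable formulas of length at most $n$. Since $\coNP\not\subseteq\NP/\poly$, for each $c$ there are infinitely many $c$-good values of $n$.

Choose $n_1<n_2<\cdots$ such that $n_c$ is $c$-good, and let $\psi_{n_c}$ be a formula that witnesses this. For all other $n$, let $\psi_n$ be a fixed unsatisfiable formula. Then $\{D_{n,\psi_n}\}$ is $k$-unmodelable on $I=\{n_1,n_2,\dots\}$.

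Under almost-everywhere hardness, we can choose $n_1<n_2<\cdots$ so that every $n\ge n_c$ is $c$-good. For $n_c\le n<n_{c+1}$ we let $\psi_n$ witness that $n$ is $c$-good, and take $I=\Nat$. In both cases every $\psi_n$ is unsatisfiable, so Lemma \ref{lem:unsat} gives the remaining assertions.
\end{proof}

\section{Separations from Standard Assumptions}\label{sec:instantiation}

We now construct certifiable generators whose entropy is an arbitrarily large polynomial in their certificate size, together with a flat NIWI.

\subsection{Preliminaries}

A \emph{family of bilinear groups} is given by a deterministic polynomial-time algorithm. On input $1^n$, it describes groups $G$ and $G_T$ of prime order $p\ge2^n$, a generator $g$ of $G$, and a non-degenerate bilinear map $e:G\times G\to G_T$. The group operations, equality tests and $e$ take polynomial time. Elements of $G$ have unique, efficiently recognizable encodings of $\kappa(n)$ bits, where $\kappa$ is a polynomial.

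For an array $A$ over $\Zp$, we write $[A]$ for the array obtained by raising $g$ to each entry. Given $[A]$, one can apply any known linear map in the exponent. Given $[A]$ and $[B]$, one can test any bilinear equation in $A$ and $B$.

\begin{definition}[\cite{bbs}]
For $\alpha,\beta\in\Zp^*$, let $U$ be the $3\times2$ matrix with columns $(\alpha,0,1)^\top$ and $(0,\beta,1)^\top$. The \textbf{decisional linear assumption} (DLIN) states that, for some family of bilinear groups, $([U],[Ur])$ and $([U],[u])$ are indistinguishable when $\alpha,\beta\in\Zp^*$, $r\in\Zp^2$ and $u\in\Zp^3$ are uniform.
\end{definition}

\begin{fact}[\cite{ns}]\label{fact:rank}
Assume DLIN, and let $n_1,n_2\ge2$ be polynomially bounded. Let $A$ be uniform among the $n_1\times n_2$ matrices of rank $2$, and $A'$ uniform among those of rank $\min(n_1,n_2)$. Then $[A]$ and $[A']$ are indistinguishable. The reduction is black-box and has polynomial loss.
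\end{fact}

We also use that a uniform matrix over $\Zp$ has full rank except with probability at most $2/p$.

A \emph{leveled fully homomorphic encryption} (FHE) scheme is a semantically secure public-key encryption scheme $(\mathsf{KeyGen},\mathsf{Encrypt},\mathsf{Decrypt})$ with a deterministic polynomial-time algorithm $\mathsf{Eval}$. Key generation takes a depth bound $\Delta$. On $n$-bit messages, the running times of the first three algorithms and the output length of $\mathsf{Eval}$ are fixed polynomials in $n$ and $\Delta$. We require perfect correctness: for all honestly generated keys, every encryption $ct$ of $\rho\in\Bit^n$, and every Boolean circuit $E$ of depth at most $\Delta$,
\[
\mathsf{Decrypt}(sk,\mathsf{Eval}(pk,E,ct))=E(\rho).
\]
Such schemes follow from learning with errors \cite{bgv}, using a truncated noise distribution.

We can now state our main theorem.

\begin{theorem}\label{thm:main}
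Assume $\coNP\not\subseteq\NP/\poly$, and let $0<\epsilon<1$. In each of the two cases below there are a polynomial $N(n)\ge n$, an efficiently samplable family $\D=\{D_n\}$, efficiently decidable sets $S_n\subseteq\Bit^{N(n)}$ and an infinite set $I$, such that $D_n$ is supported in $S_n$, $|S_n|\le2^{N^\epsilon}$, and $\D$ is $k$-unmodelable on $I$.
\begin{enumerate}
\item If DLIN holds, then $D_n$ is uniform on $S_n$ and $k=(1-o(1))\,N\log p/\kappa\ge N^{1-\epsilon}$.
\item If a NIWI and a leveled FHE scheme exist, then $k\ge N-N^\epsilon$.
\end{enumerate}
If unsatisfiability is almost-everywhere hard, one can take $I=\Nat$.
\end{theorem}

Theorem \ref{thm:informal} follows from Fact \ref{fact:test} and Claim \ref{clm:consequences}, applied with a slightly smaller $\epsilon$. For groups with $\kappa=(1+o(1))\log p$, the first case already gives $k=(1-o(1))N$.

\subsection{DLIN Implies Flat Certifiable Generators}

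\begin{lemma}\label{lem:tensor}
Assume DLIN. There is a constant $c_1$ such that, for every constant $d\ge2$, there is a flat certifiable generator with
\[
m=\big(n^d+dn(n-2)\big)\kappa,\qquad\sigma=n^{c_1},\qquad k=(n-2)^d\lfloor\log p\rfloor.
\]
\end{lemma}
\begin{proof}
$\Gen(1^n)$ draws independent matrices $K_1,\dots,K_d\in\Zp^{(n-2)\times n}$, each uniform among those of rank $n-2$. It then draws $T$ uniformly from
\[
\ker K_1\otimes\dots\otimes\ker K_d\subseteq(\Zp^n)^{\otimes d}.
\]
It outputs $v=([K_1],\dots,[K_d],[T])$ and $w=(K_1,\dots,K_d)$, with each entry of $w$ written as a $\kappa$-bit integer in $\{0,\dots,p-1\}$.

$\Cert(1^n,v)$ first checks that $v$ consists of encodings of group elements. It then uses the pairing to check, for each $j$, that applying $K_j$ along the $j$th axis of $T$ gives zero:
\[
\sum_{i=1}^n(K_j)_{h,i}\,T_{i_1,\dots,i_{j-1},i,i_{j+1},\dots,i_d}=0\qquad\text{for every row $h$ and all remaining indices.}
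\]
The equations for axis $j$ say that $T\in\Zp^n\otimes\dots\otimes\ker K_j\otimes\dots\otimes\Zp^n$. The intersection of these $d$ spaces is $\bigotimes_j\ker K_j$, as one sees by extending a basis of each kernel to a basis of $\Zp^n$.

If any check fails, $C_v$ is the constant $0$. Otherwise $C_v$ has $[K_1],\dots,[K_d]$ hardwired. It accepts $w$ if $w$ consists of $d$ matrices of rank $n-2$, with entries in $\{0,\dots,p-1\}$, that exponentiate to the hardwired values. We pad these circuits to a common number of gates.

Completeness is immediate. The circuit $C_v$ does not contain $[T]$, and its size is $d$ times a polynomial in $n$ that is independent of $d$. It is satisfiable exactly when every $K_j$ has rank $n-2$ and $T\in\bigotimes_j\ker K_j$, and its satisfying assignment is then unique. Each tuple of such matrices admits exactly $p^{2^d}$ tensors. Hence the generator is flat, and at most $p^{dn^2+2^d}$ strings $v$ have $C_v$ satisfiable. Since $p\le2^\kappa$, a constant $c_1$ independent of $d$ meets both requirements on $\sigma$ for all large $n$.

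It remains to prove pseudoentropy. For $0\le j\le d$, let $Y_j$ be the following distribution of $v$. The matrices $K_1,\dots,K_j$ are uniform of rank $2$, the others are uniform of rank $n-2$, and $T$ is uniform in $\bigotimes_i\ker K_i$. Then $Y_0$ is the output of $\Gen$. In $Y_d$, given the matrices, $T$ is uniform in a space of dimension $(n-2)^d$, so $Y_d$ has min-entropy at least $k$. We show that $Y_{j-1}$ and $Y_j$ are indistinguishable, in two steps.

\paragraph{Lowering the rank of $K_j$.}
We can sample $Y_{j-1}$ as follows. Draw the matrices $K_i$ for $i\ne j$, and let $Z=\bigotimes_{i\ne j}\ker K_i$. Draw a uniform $2$-dimensional subspace $V\subseteq\Zp^n$, and fix $B\in\Zp^{(n-2)\times n}$ with kernel $V$. Set $K_j=AB$ for a uniform invertible $(n-2)\times(n-2)$ matrix $A$. Draw $T$ uniformly from $V\otimes Z$, with $V$ on axis $j$.

Let $Y'_j$ be the result of the same process when $A$ is uniform of rank $2$. The process uses $A$ only to compute $[AB]$, for which $[A]$ suffices. By Fact \ref{fact:rank}, $Y_{j-1}$ and $Y'_j$ are indistinguishable.

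\paragraph{Spreading $T$ over the larger kernel.}
In $Y'_j$, the matrix $K_j$ is uniform among the rank-$2$ matrices that vanish on $V$. The number of these matrices does not depend on $V$. So $(V,K_j)$ is uniform among all pairs in which $K_j$ has rank $2$ and $V\subseteq\ker K_j$. Every such kernel has dimension $n-2$. Hence $K_j$ is uniform of rank $2$ and, given $K_j$, the space $V$ is a uniform $2$-dimensional subspace of $W=\ker K_j$.

The matrices therefore have the same distribution in $Y'_j$ and $Y_j$. Fix them, and choose bases that identify $W\otimes Z$ with the matrices of shape $(n-2)\times\dim Z$. Note that $2\le\dim Z\le n^{d-1}$.

In $Y_j$, the tensor $T$ is a uniform matrix of this shape. In $Y'_j$, its columns are independent and uniform in a uniform $2$-dimensional subspace. In the latter case $T$ has rank $2$ except with probability $2/p$, and conditioned on this it is uniform among the matrices of rank $2$. The identification is a known linear map and can be applied in the exponent. By Fact \ref{fact:rank}, $Y'_j$ and $Y_j$ are indistinguishable.
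\end{proof}

\subsection{DLIN Implies Flat Proofs}

The following construction is that of \cite{gos}, with the proofs for individual constraints written in the style of \cite{grothsahai}. We give it in full because we need flatness.

\begin{lemma}\label{lem:niwi}
If DLIN holds, there is a flat NIWI.
\end{lemma}
\begin{proof}
Let $C$ have $\omega$ wires, and assign a variable $b_i\in\Zp$ to wire $i$. Let $\mathcal F$ be the following list of affine forms:
\begin{itemize}
\item $b_i$, for each wire $i$;
\item $b_i+b_j+2b_l-2$, for each gate with inputs $i,j$ and output $l$;
\item $2b_o-2$, for the output wire $o$.
\end{itemize}
For $p\ge5$, all these forms take values in $\{0,1\}$ exactly when $b$ lists the wire values of an accepting computation of $C$.

\paragraph{The proof system.}
A proof begins with a key $([U],[u_0])$, where $U$ has the form used in DLIN and $u_0\in\Zp^3$. Put $u_1=u_0+(0,0,1)^\top$. The rest of the proof has two halves, indexed by $\tau\in\{0,1\}$. Half $\tau$ contains $[c_i]$ with $c_i\in\Zp^3$ for each wire, and $([A_f],[B_f])$ with $A_f,B_f\in\Zp^{3\times2}$ for each $f\in\mathcal F$. For $f(b)=f_0+\sum_if_ib_i$, put $c_f=f_0u_\tau+\sum_if_ic_i$. The verifier checks the encodings and the form of $U$. It then uses the pairing to check, in both halves and for all $f$, that
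\begin{equation}\label{eq:check}
c_f(c_f-u_\tau)^\top=A_fU^\top+UB_f^\top.
\end{equation}

The prover, holding the wire values $b$, draws a uniform key and generates the two halves independently. In half $\tau$ it sets $c_i=b_iu_\tau+Ur_i$ for uniform $r_i\in\Zp^2$. Then $c_f=f(b)u_\tau+Ur_f$, where $r_f=\sum_if_ir_i$. One solution of \eqref{eq:check} is
\[
(A_f,B_f)=\begin{cases}\big(0,\ (c_f-u_\tau)r_f^\top\big)&\text{if }f(b)=0,\\ \big(c_fr_f^\top,\ 0\big)&\text{if }f(b)=1.\end{cases}
\]
The prover adds $(UR_f,-UR_f^\top)$ to this solution, for a uniform $R_f\in\Zp^{2\times2}$. All of this can be computed in the exponent from the key.

\paragraph{The accepted proofs.}
Fix a key and a nonzero vector $z$ with $z^\top U=0$. The linear map $(A,B)\mapsto AU^\top+UB^\top$ has image $\{M:z^\top Mz=0\}$. Indeed, in a basis that begins with the columns of $U$, the image consists of the matrices whose $(3,3)$ entry is zero. The kernel therefore has dimension $12-8=4$, and so equals $\{(UR,-UR^\top)\}$. It follows that \eqref{eq:check} is solvable exactly when
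\begin{equation}\label{eq:solvable}
(z^\top c_f)\,(z^\top c_f-z^\top u_\tau)=0.
\end{equation}
In that case it has $p^4$ solutions, and the prover's solution is uniform among them. There are two cases for half $\tau$.
\begin{itemize}
\item Suppose $u_\tau\notin\spn(U)$. Each $c_i$ can be written uniquely as $b_iu_\tau+Ur_i$, and \eqref{eq:solvable} says that $f(b)\in\{0,1\}$. So $(c_i)_i$ extends to an accepted half exactly when $b$ is an accepting computation. The vectors $r_i$ are unconstrained.
\item Suppose $u_\tau\in\spn(U)$. Now \eqref{eq:solvable} says that $c_f\in\spn(U)$. So $(c_i)_i$ extends to an accepted half exactly when every $c_i$ lies in $\spn(U)$. The prover's $c_i$ are independent and uniform in $\spn(U)$. In particular, the distribution of this half does not depend on the witness.
\end{itemize}

\paragraph{Soundness and flatness.}
Since $\alpha,\beta\ne0$, the vector $(0,0,1)^\top$ is not in $\spn(U)$. So at least one half falls under the first case, and an accepted proof implies that $C$ is satisfiable.

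Suppose that $C$ has exactly one satisfying assignment. In either case, half $\tau$ has exactly $p^{2\omega+4|\mathcal F|}$ accepted values, and the prover's half is uniform among them. This number does not depend on the key, and the key is uniform. Hence the system is flat.

\paragraph{Witness indistinguishability.}
We change the witness in one half at a time. For either $\tau$, the vector $u_\tau$ is uniform in an honest key and determines $u_{1-\tau}$. By DLIN, we may replace it with a uniform vector of $\spn(U)$. We can then change the witness in half $\tau$ without changing the distribution of the proof. A second application of DLIN makes $u_\tau$ uniform again.
\end{proof}

\subsection{Homomorphic Encryption Implies Near-Maximal Separation}

\begin{lemma}\label{lem:fhe}
Assume that leveled FHE exists. There is a constant $c_1$ such that, for every constant $d$, there is a certifiable generator with $m\le n^d+n^{c_1}$, $\sigma=n^{c_1}$ and $k=n^d$.
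\end{lemma}
\begin{proof}
Public-key encryption implies one-way functions, so there is a pseudorandom function $F_\rho:\Bit^n\to\Bit$ with key $\rho\in\Bit^n$ \cite{hill,ggm}. Let it be computed by circuits of size $n^{c'}$, where $c'\ge1$. For $y\in\Bit^{n^d}$, let $E_y(\rho)$ test whether $F_\rho(i)=y_i$ for all $i\le n^d$. For large $n$, this circuit has depth at most $\Delta=n^{c'+1}$, a bound that is independent of $d$.

$\Gen(1^n)$ draws $\rho$, generates $(pk,sk)$ for depth $\Delta$ with coins $r_1$, and encrypts $\rho$ to $ct$ with coins $r_2$. It sets $y=(F_\rho(i))_{i\le n^d}$ and outputs $v=(pk,ct,y)$ and $w=(\rho,r_1,r_2)$.

$\Cert(1^n,v)$ computes $ct'=\mathsf{Eval}(pk,E_y,ct)$, enforcing the time and length bounds of $\mathsf{Eval}$ on malformed inputs. The circuit $C_v$ has $(pk,ct,ct')$ hardwired. It accepts $(\rho,r_1,r_2)$ if three conditions hold: $r_1$ generates a key pair $(pk,sk)$ with the given $pk$, encrypting $\rho$ with $r_2$ gives $ct$, and $\mathsf{Decrypt}(sk,ct')=1$. The sizes of $C_v$, $w$, $pk$ and $ct$ are bounded by a polynomial that is independent of $d$.

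Completeness follows from the correctness of the scheme. If $C_v(w)=1$, perfect correctness gives $E_y(\rho)=1$. So $w$ determines all of $v$, which proves sparsity.

For pseudoentropy, semantic security lets us replace $ct$ with an encryption of $0^n$. The key $\rho$ then affects only $y$, so we may replace $y$ with a uniform string. The result has min-entropy at least $n^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general}, using Lemmas \ref{lem:tensor} and \ref{lem:niwi} in the first case and Lemma \ref{lem:fhe} in the second. There is a constant $c_2\ge2$, independent of $d$, such that $\sigma+\mu\le n^{c_2}$ and, in the first case, $\kappa\le n^{c_2}$. Choose $d>c_2/\epsilon$. Since $N\ge n^d$, we have $\log|S_n|\le n^{c_2}\le N^\epsilon$.

In the first case, $N=(1+o(1))n^d\kappa$ and $k=(1-o(1))n^d\log p$. Hence $k=(1-o(1))N\log p/\kappa\ge N/\kappa\ge N^{1-\epsilon}$ for large $n$. In the second case, $N-k\le n^{c_1}+\mu\le N^\epsilon$.
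\end{proof}

\section{Uniform Samplers and Sparse Languages in $\mathsf P$}

To make the sampler and the test uniform, we need to generate the formulas $\psi_n$ in polynomial time. We use two standard sources of explicit hard formulas.

A \emph{refutation system} is a deterministic polynomial-time verifier $\Pi(\psi,\eta)$ such that $\psi$ is unsatisfiable if and only if some $\eta$ is accepted. It is \emph{optimal} if, for every other system, its shortest refutations are at most polynomially longer.

\begin{fact}\label{fact:explicit}
The following hold.
\begin{enumerate}
\item (By padding; see \cite{book}.) If $\mathsf{NE}\ne\mathsf{coNE}$, some unary language is in $\coNP$ but not in $\NP$.
\item (\cite{kp}; see also \cite{ilango}.) If no refutation system is optimal, then for every system $\Pi$ there is a polynomial-time map from $1^i$ to unsatisfiable formulas $\varphi_i$ whose shortest $\Pi$-refutations are not bounded by any polynomial in $i$.
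\end{enumerate}
\end{fact}

We say that DLIN is \emph{quasi-polynomially hard} if, for every constant $c$ and all large $n$, circuits of size $n^{c\log n}$ have advantage at most $n^{-c\log n}$ against it.

\begin{theorem}\label{thm:uniform}
Assume DLIN and $\mathsf{prBPP}=\mathsf{prP}$, and let $0<\epsilon<1$.
\begin{enumerate}
\item If $\mathsf{NE}\ne\mathsf{coNE}$, there are a language $S\in\mathsf P$, a polynomial $N$, a family $\D$ with a uniform efficient sampler, and an infinite set $I$ with the following properties. The family $\D$ is $k$-unmodelable on $I$ for some $k\ge N^{1-\epsilon}$. For $n\in I$, the set $S_n=S\cap\Bit^{N(n)}$ has at most $2^{N^\epsilon}$ elements, and $D_n$ is the uniform distribution on it.
\item If DLIN is quasi-polynomially hard and no refutation system is optimal, the same conclusion holds, with the last sentence true for all large $n$. Moreover, $S$ has at most $2^{N^\epsilon}$ strings of every length $N$.
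\end{enumerate}
\end{theorem}
\begin{proof}
Fix the construction and the parameters from the first case of Theorem \ref{thm:main}. Consider the promise problem whose input is $1^n$, $1^s$, a formula $\psi$ and an $s$-attack. In the yes-instances the advantage on $D_{n,\psi}$ is at least $1/s$, and in the no-instances it is at most $1/(3s)$. Sampling places this problem in $\mathsf{prBPP}$, so a deterministic polynomial-time algorithm $\mathsf{Check}$ solves it.

In each part we will choose a polynomial-time computable sequence of formulas $\varphi_i$. Let $b$ be an integer such that $\varphi_i$ has length at most $i^b$ for large $i$. We will show:
\begin{quote}
$(*)$ For every $c$, there are infinitely many $i$ such that $\varphi_i$ is unsatisfiable and, for $n=i^b$, the distribution $D_{n,\varphi_i}$ is $(k(n),n^c)$-unmodelable.
\end{quote}
This suffices. Put $\psi_n=\varphi_{\lfloor n^{1/b}\rfloor}$ and $D_n=D_{n,\psi_n}$, and let $S$ be the union of the sets $S_{n,\psi_n}$ over all large $n$. The polynomial $N$ is eventually increasing, so the length of a string determines $n$, and $S\in\mathsf P$. We obtain $I$ from $(*)$ as in the proof of Theorem \ref{thm:general}. Lemma \ref{lem:unsat} gives the size bound and the flatness of $D_n$ whenever $\psi_n$ is unsatisfiable.

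For (1), take a unary language $\Lambda\in\coNP\setminus\NP$. By the Cook--Levin theorem, we can choose $\varphi_i$ to be unsatisfiable exactly when $1^i\in\Lambda$. Suppose that $(*)$ fails for some $c$. Consider the machine that, on input $1^i$, sets $n=i^b$, guesses an $n^c$-attack on $D_{n,\varphi_i}$, and runs $\mathsf{Check}$. For large $i$, it has an accepting path if $1^i\in\Lambda$, and by Lemma \ref{lem:sat} it has none otherwise. Thus $\Lambda\in\NP$, a contradiction.

For (2), we need a quantitative form of Lemma \ref{lem:sat}. For an $s$-attack, each reduction in Lemmas \ref{lem:sat}, \ref{lem:tensor} and \ref{lem:niwi} has size $\poly(n,s)$, loses a factor $\poly(n,s)$ in advantage, and has statistical error at most $\poly(n,s)\cdot2^{-n}$. Quasi-polynomial hardness therefore gives a constant $n_0$ with the following property. For all $n\ge n_0$, all $s\le n^{\lfloor\log n\rfloor}$, and all satisfiable $\psi$ of length at most $n$, every $s$-attack has advantage at most $1/(3s)$ on $D_{n,\psi}$.

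Define a system $\Pi$ that accepts two kinds of refutation of $\psi$. The first is a truth table showing that $\psi$ is unsatisfiable. The second consists of $1^n$, $1^s$ and an $s$-attack that $\mathsf{Check}$ accepts, where $n\ge\max(n_0,\len(\psi))$ and $s\le n^{\lfloor\log n\rfloor}$. The first kind makes $\Pi$ complete, and the choice of $n_0$ makes it sound.

Let $\varphi_i$ be the sequence that Fact \ref{fact:explicit} gives for $\Pi$. Every $\varphi_i$ is unsatisfiable. If $(*)$ failed for some $c$, then for all large $i$ the formula $\varphi_i$ would have a refutation of the second kind with $n=i^b$ and $s=n^c$. Its length is polynomial in $i$, a contradiction.
\end{proof}

\section*{Generative AI Use Disclosure}

The results and the text of this paper were produced by an AI system.

\end{document}
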